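# Square roots of symplectic $L$-functions and spin structures on the cohomology of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abdurrahman and Venkatesh discovered that the second Chern class governs the central value of an unramified symplectic $L$-function modulo squares. We show that it governs the square root itself: every trivialization of $c_2$ determines a square root, with its sign. This follows from a canonical isomorphism, over the moduli of curves in all odd characteristics, between the gerbe of spin structures on $H^1$ and the fibre integral of $c_2$. We obtain a preferred square root for every anomaly-free representation of a simply connected group. For a compatible system pulled back along a cover of even degree, we prove that the square root is independent of $\ell$.

## 1. Introduction

We want to extract a square root, with a definite sign, from the central value of a symplectic $L$-function.

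Let $X$ be a smooth projective geometrically connected curve over $\mathbf F_q$, with $q$ odd. Let $\Lambda$ be a complete noetherian local ring whose residue field $F$ is finite of characteristic $\ell\nmid 2q$, and fix $\sqrt q\in\Lambda$. Let $V$ be a symplectic local system of free $\Lambda$-modules on $X$, and suppose that its reduction $\bar V$ has no geometric invariants. Then $H=H^1(X_{\bar{\mathbf F}_q},V)$ is a free module with a perfect symmetric form. The normalized Frobenius $\bar{\mathrm F}=\mathrm F/\sqrt q$ lies in $\mathrm{SO}(H)$, and the central value is
$$L(X,V)=\det(1-\bar{\mathrm F}\mid H).$$

Attached to these data are two sets, each with two elements and an action of $\mathrm{Gal}(\bar F/F)$.

- The first is the set of lifts of $-\bar{\mathrm F}$ to $\mathrm{Spin}(H)$, over the unramified quadratic extension $\Lambda'$ of $\Lambda$. The trace of such a lift on the spinor module is a square root of $L(X,V)$.
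- The second is the set $\mathrm{CS}(X,V)$ of trivializations of the mod 2 Chern class $c_2(\bar V)$. These are the $3$-cochains on $X$ with coboundary $c_2(\bar V)$, taken modulo coboundaries. There are two because $H^4(X,\mathbf Z/2)=0$ and $H^3(X,\mathbf Z/2)=\mathbf Z/2$.

> **Theorem A** (proved in §6). There is a canonical Galois-equivariant bijection between these two sets. Consequently every $t\in \mathrm{CS}(X,V)$ determines an element
> $$\sqrt L(X,V;t)\in\Lambda',\qquad \sqrt L(X,V;t)^2=L(X,V).$$
> It changes sign when $t$ is changed, and its formation commutes with local homomorphisms of coefficient rings.

Abdurrahman and Venkatesh [AV] proposed the formula
$$L(X,\bar V)=\mathrm{trace}_X(\bar V^*c_{\mathrm{et}})\quad\text{in } F^\times/2, \tag{1.1}$$
where the left side is read as a spinor norm if the value vanishes. They proved it for geometrically surjective $\bar V$, under congruence and coprimality conditions on $q$ and $\#F$. In our terms, (1.1) says that the two Galois sets are abstractly isomorphic, so Theorem A gives it without those conditions. But there are two isomorphisms, and (1.1) does not distinguish them. Choosing between them is the problem of the sign.

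When the Chern class is trivialized universally, no choice remains.

> **Theorem B** (proved in §6). Let $\check G$ be a split simply connected semisimple group over $\mathbf Z_\ell$. Let $M$ be a symplectic representation which is *anomaly-free*, meaning that $c_2(M)\in H^4(B\check G(\mathbf C),\mathbf Z)$ is divisible by $2$.
>
> - (a) For every $\rho:\pi_1(X)\to\check G(\Lambda)$ such that $\bar M_\rho$ has no geometric invariants, $L(X,M_\rho)$ has a preferred square root in $\Lambda$, functorial in $\Lambda$.
> - (b) For a family of such pairs $(X,\rho)$ over an $\mathbf F_q$-variety $S$, the orthogonal local system $H^1(M_\rho)(1/2)$ on $S$ has a preferred spin structure. The square roots in (a) are the Frobenius traces of its spinor local system.

Here and in §§6–7, geometric Frobenius acts on the half twist by $-1/\sqrt q$.

### 1.1. The theorem in families

The meaning of "canonical" comes from a statement about all families of curves at once.

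> **Main theorem** (stated precisely as Theorem 2.2). Over any base on which $2\ell$ is invertible, the gerbe of spin structures on the cohomology of a symplectic $\bar{\mathbf F}_\ell$-local system is isomorphic to the fibre integral of $c_2$. Exactly one system of such isomorphisms is compatible with base change, disjoint unions and normalization of nodes, and is the standard one for the trivial local system.

This construction takes place one prime $\ell$ at a time. The following result shows that the signs nevertheless fit together.

> **Theorem C** (proved in §7). Let $E$ be a number field containing $\sqrt q$. Let $(V_\lambda)$ be a compatible system of symplectic $\mathfrak o_{E,\lambda}$-local systems on $X$, pure of weight zero. Let $f:Y\to X$ be a finite separable map of even degree from a smooth projective curve, possibly ramified and possibly disconnected. Then there is a single $s\in E$ such that
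> $$\sqrt L(Y,f^*V_\lambda;f^*t)=s\quad\text{in }E_\lambda$$
> for every $\lambda\nmid 2q$ at which $f^*\bar V_\lambda$ has no geometric invariants, and every $t\in\mathrm{CS}(X,V_\lambda)$.

For a double cover with character $\eta$, this is a signed square root of $L(X,V)L(X,V\otimes\eta)$. In rank two that product is the one in Waldspurger's formula. Theorem C allows any rank and any even degree, and uses no period formula.

### 1.2. The proof strategy

Let $D$ be the difference of the two gerbes. We must trivialize it in a preferred way.

- **Over $\mathbf C$ (§3).** We add handles to the surface, increasing the genus and the monodromy group together. The mod 2 cohomology of $\mathrm{Sp}_{2r}(\bar{\mathbf F}_\ell)$ begins in degree four. A theorem of Galatius and Randal-Williams then shows that the limiting moduli space has no $H^1$ and very little $H^2$. One example in genus two shows that $D$ is trivial there, and the trivialization is unique.
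- **Step (a): descent to $\mathbf Q$ (§4).** Uniqueness makes the trivialization Galois-invariant. The remaining constant is fixed at a rational nodal curve.
- **Step (b): characteristic $p$ (§5).** We show that the trivialization is unramified at $p$, even when $p$ divides the order of the monodromy group. A linear system on $X\times\mathbf P^1$ reduces this to a Sylow $2$-subgroup.

### 1.3. Discussion

**1.3.1. Quantization.** Ben-Zvi, Sakellaridis and Venkatesh seek square roots of $L$-functions attached to symplectic representations without a polarization, and leave the signs unspecified [BZSV, §1.1 and §11.10]. This problem also motivates [AV, §1.3.1]. Theorem B supplies both the quantization and the sign for simply connected groups.

Related structures occur on the automorphic side. See Lysenko [Ly] for geometric Waldspurger periods, and Liu and Wang [LW] for Clifford algebras acting on geometric periods. A spin gerbe on the stack of local systems occurs as a twist in [AR, §0.6]. We know of no earlier arithmetic identification of such a gerbe with the integral of $c_2$.

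**1.3.2. Earlier ideas used here.** The torsor $\mathrm{CS}(X,V)$ is of the kind used by Freed and Quinn [FQ] in topology and by Kim [Ki] in arithmetic. Over $\mathbf C$, the equality of the *classes* of the two gerbes is in the spirit of Witten's $\mathrm{SU}(2)$ anomaly [Wi] and the family signature theorem [RW].

From [AV] we take the use of moduli of curves with non-abelian level structure, which they credit to Sawin. We also take their use of irreducibility in large genus and of covers of odd degree. Neither of their main theorems is used in the proofs.

**1.3.3. What is not proved.** We treat unramified local systems over function fields of odd characteristic, and prove nothing over number fields. Independence of $\ell$ is proved in the setting of Theorem C, but not for all the square roots of Theorem B. We do not compare our signs with those of automorphic periods.

### 1.4. Notation

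Put $k=\bar{\mathbf F}_\ell$, with $\ell$ odd, and let $\Gamma=\mathrm{Sp}_{2r}(k)$, a discrete group. The letter $G$ denotes a subgroup $\mathrm{Sp}_{2r}(F)$ with $F\subset k$ finite and $\#F>9$. Such a group is perfect and has $H_2(G,\mathbf Z)=0$ [St].

Cohomology has coefficients $\mathbf Z/2$ unless others are shown. A *gerbe* is a $\mathbf Z/2$-gerbe, and a *trivialization* is an isomorphism class of global objects. Trivializations, when they exist, form a torsor under $H^1$. A central extension of $\pi_1$ by $\pm1$ defines a gerbe whose trivializations are the splittings.

From now on a *curve* is proper and at worst nodal, and need not be connected.

## 2. The two gerbes

### 2.1. Trivializations

**Lemma 2.1.** *Let $D$ be a gerbe on an algebraic stack $S$, smooth over $\mathbf Z[1/2]$ or over a field of characteristic different from $2$.*

1. *Trivializations that agree on a dense open substack agree. A trivialization on a dense open substack extends to $S$ if it extends generically along each divisor.*
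2. *Let $\pi:S'\to S$ be smooth and surjective, with geometrically connected generic fibres. Then pullback is injective on trivializations. A trivialization on $S'$ descends if its two pullbacks to $S'\times_SS'$ agree.*

*Proof.* Part (1) is purity. In (2) we have $\pi_*\mathbf Z/2=\mathbf Z/2$. This gives injectivity and makes descent a local question on $S$. So we may assume that $D$ is trivial and that $\pi$ has a section $\sigma$. If the two pullbacks of $a\in H^1(S')$ agree, then pulling back along $(\mathrm{id},\sigma\pi)$ gives $a=\pi^*\sigma^*a$. ∎

### 2.2. Moduli

Let $\mathfrak B$ be the stack over $\mathbf Z[1/2\ell]$ that classifies square roots $k(1/2)$ of the Tate twist $k(1)$. Let $\mathfrak M^G$ be the stack over $\mathfrak B$ of curves $X$ with an étale $G$-torsor. The torsor defines a symplectic local system $V$ of rank $2r$ over $k$.

Torsors deform uniquely with the curve. Hence $\mathfrak M^G$ is smooth over $\mathbf Z[1/2\ell]$, and the singular curves form a relative normal crossings divisor.

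### 2.3. The Chern–Simons gerbe

Friedlander and Mislin [FM] prove that, for a split reductive group, the discrete group of $k$-points has the same mod 2 cohomology as the classifying space of the corresponding complex group. In particular $H^i(\Gamma)=0$ for $i=1,2,3,5$, and $H^4(\Gamma)$ is generated by the second Chern class.

Fix a normalized cocycle $c$ representing this class. Since the lower cohomology vanishes, any two choices are related by an essentially unique homotopy. Thus what follows is independent of $c$ and functorial for $\mathrm{Aut}(k)$.

For a family of curves $f:X\to S$, the trace map $Rf_*\mathbf Z/2\to\mathbf Z/2[-2]$ turns the $4$-cocycle $V^*c$ on $X$ into a gerbe on $S$. We call it $\mathrm{CS}$. It is multiplicative in disjoint unions, is unchanged by normalizing nodes, and is trivialized when $V$ is trivial.

### 2.4. The spin gerbe

Over the locus of smooth curves put $\mathcal H^i=R^if_*V\otimes k(1/2)$. Then $\mathcal H^1$ is an orthogonal local system of even rank, and $\mathcal H^0$ is dual to $\mathcal H^2$.

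The monodromy of $\mathcal H^1$ has determinant one. By Chebotarev it suffices to check this for Frobenius elements. There the determinant is the root number, which is $1$ by Deligne's product formula [De, Theorem 7.11], because $V$ is unramified with trivial determinant. Compare [AV, §3.3].

We may therefore pull back the double cover $\mathrm{Spin}\to\mathrm{SO}$ to obtain a gerbe $\mathrm{Spin}(\mathcal H^1)$. For a character $\chi$ with values in $k^\times$, let $\sqrt\chi$ be the gerbe of its square roots. Define
$$T=\mathrm{Spin}(\mathcal H^1)\cdot\sqrt{\det\mathcal H^0}^{\,-1}.$$

We need one fact from linear algebra. Let $H$ be an even-dimensional orthogonal space, $U\subset H$ an isotropic subspace, and $P\subset \mathrm{SO}(H)$ its stabilizer. There is an isomorphism of algebraic double covers of $P$
$$\mathrm{Spin}(H)\simeq\mathrm{Spin}(U^\perp/U)\cdot\sqrt{\det U}. \tag{2.1}$$
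It is unique, because $P$ is connected. For the same reason it is transitive in flags $U_1\subset U_2$ and compatible with orthogonal sums.

Write $\mathrm{Trd}$ for the reduced trace of the Clifford algebra, that is, the trace on the full spinor module. Suppose that $\tilde g$ lifts $g$ and, in the second formula, that $g\in P$ and $\tilde g$ corresponds to $(\bar g,u)$ under (2.1). Then
$$\mathrm{Trd}(\tilde g)^2=\det(1+g),\qquad \mathrm{Trd}(\tilde g)=\mathrm{Trd}(\bar g)\,u^{-1}\det(1+g\mid U). \tag{2.2}$$
Both identities are checked on a maximal torus. All of this holds over local rings containing $1/2$.

### 2.5. Nodes

Let $X$ be a curve with normalization $\tilde X$, and let $X_t$ be a nearby smooth curve. For a node $x$, let $\varepsilon_x$ be the sign line of its two branches. Put
$$N_0=\bigoplus_x\varepsilon_x(1/2),\qquad N=\bigoplus_x V_x\otimes\varepsilon_x(1/2).$$
Picard–Lefschetz theory gives an isotropic subspace $U\subset\mathcal H^1(X_t)$ with
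$$0\to\mathcal H^0(X_t)\to\mathcal H^0(\tilde X)\to N\to U\to0,\qquad U^\perp/U=\mathcal H^1(\tilde X). \tag{2.3}$$

The local monodromy at $X$ acts trivially on $\mathcal H^0$, on $U$ and on $U^\perp/U$. It therefore acts through an $\ell$-group, which has a unique lift of odd order to the spin group. So $T$ has a distinguished trivialization on the smooth-curve locus of the strict localization at $X$. The local objects of $T$ isomorphic to these distinguished ones form a gerbe on all of $\mathfrak M^G$, which we again call $T$.

Since $V$ is symplectic, $\det N=(\det N_0)^{2r}$ as characters. We give this character the square root $(\det N_0)^r$. Then (2.1) and (2.3) yield a *gluing isomorphism*
$$T(X)\simeq T(\tilde X). \tag{2.4}$$

This works in families. The sequence (2.3) consists of local systems on the punctured henselization of an affine chart along a stratum. Gerbes on the henselization are the same as gerbes on the stratum, by affine base change [Ga]. The isomorphism respects lifts of odd order, so it extends over the locus where further nodes appear. Thus (2.4) is defined for every *partial* normalization. By the properties of (2.1), it is transitive and compatible with the evident isomorphism $T(X_1\sqcup X_2)\simeq T(X_1)T(X_2)$.

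We call the reverse operation *adding nodes*. One chooses unordered pairs of smooth points and, for each pair, an isomorphism between the two fibres of the torsor. We allow the structure group to be enlarged inside $\Gamma$ before choosing these isomorphisms.

### 2.6. The trivial local system

Suppose $V=k^{2r}$, and put $A^i=R^if_*k(1/2)$. Then $A^1$ is symplectic and $\mathcal H^i=A^i\otimes k^{2r}$. Since $\mathrm{Sp}(A^1)$ is simply connected, its map to $\mathrm{SO}(\mathcal H^1)$ has a unique algebraic lift to the spin group. Together with the square root $(\det A^0)^r$ of $\det\mathcal H^0$, this trivializes $T$.

This trivialization lifts unipotent elements to unipotent elements, so it extends to nodal curves. It is also compatible with (2.4). Indeed $U=U_0\otimes k^{2r}$ for an isotropic $U_0\subset A^1$. On the connected stabilizer of $U_0$, the only algebraic square root of $\det U$ is $(\det U_0)^r$.

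### 2.7. Statement of the theorem

Put $D=T\cdot\mathrm{CS}^{-1}$. A trivialization of $D$ is an isomorphism between $T$ and $\mathrm{CS}$, up to isomorphism. For trivial $V$, §2.3 and §2.6 give a trivialization $\tau^0$ of $D$.

**Theorem 2.2.** *There is a unique system of trivializations $\tau$ of $D$ on the stacks $\mathfrak M^G$ with the following properties, each holding in families.*

- (a) *It is compatible with the inclusions $G\subset G'$.*
- (b) *$\tau(X)=\tau(\tilde X)$ for every partial normalization $\tilde X\to X$.*
- (c) *$\tau(X_1\sqcup X_2)=\tau(X_1)\tau(X_2)$.*
- (d) *$\tau=\tau^0$ when $V$ is trivial.*

By uniqueness, $\tau$ is equivariant for $\mathrm{Aut}(k)$.

## 3. The theorem in topology

In this section we work over $\mathbf C$ and trivialize $k(1/2)$. A *connected cover* means a connected curve with a connected torsor under some finite subgroup of $\Gamma$. The gerbe $D$ is defined on the moduli stacks of connected covers by pullback.

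**Proposition 3.1.** *On these stacks there are trivializations $\tau$ of $D$ such that:*

- (L) *$\tau$ is unchanged when one connected cover is obtained from another by adding nodes;*
- (S) *$\tau(X_1\cup X_2)=\tau(X_1)\tau(X_2)$ when two connected covers with the same group are joined at one node;*
- (N) *$\tau=\tau^0$ when the group is trivial.*

### 3.1. Stable cohomology

For $n\ge1$, let $\mathcal S_n$ be the moduli space of closed connected oriented surfaces with a flat $\Gamma$-bundle and $n$ disjoint parametrized discs over which the bundle is trivialized. Removing two discs and gluing the boundaries is the topological form of adding a node and then smoothing it. In this form (2.3) is the Mayer–Vietoris sequence.

To add a *handle of type* $\gamma\in\Gamma$, perform this operation on two small discs inside the first disc, glue the bundles by $\gamma$, and shrink the first disc.

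Choose $G_1\subset G_2\subset\cdots$ with union $\Gamma$. Add handles whose types generate $G_1$, then many handles of type $1$, then handles whose types generate $G_2$, and so on. Here "many" means at least the number $g_0(G_i)$ of §4.1. Let $\mathcal S_n^\infty$ be the resulting mapping telescope. A cohomology class on it is the same as a compatible sequence of classes on the stages.

The input from topology is the following case of [GRW, Theorem 1.5]:

> Let $Q$ be a finite group and $n\geq 1$. Consider the moduli space of connected oriented surfaces with $n$ boundary circles and a connected $Q$-torsor trivialized on the boundary. After stabilization by handles of type $1$, its Pontryagin–Thom map to $\Omega^\infty(\mathrm{MTSO}(2)\wedge BQ_+)$ is a homology isomorphism.

Passing to the limit over the $G_i$, we find that $\mathcal S_n^\infty$ has the homology of
$$\Omega^\infty\mathrm{MTSO}(2)\times\Omega^\infty W,\qquad W=\mathrm{MTSO}(2)\wedge B\Gamma .$$

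**Lemma 3.2.** *The components of $\mathcal S_n^\infty$ are distinguished by the genus, and $H^1(\mathcal S_n^\infty)=0$. There is a constant $b\in\{0,1\}$ such that $[T]=b\,[\mathrm{CS}]$ in $H^2(\mathcal S_1^\infty)$.*

*Proof.* The groups $\pi_i\mathrm{MTSO}(2)$ vanish for $i<-2$, and for $i=-2,-1,0,1$ they are $\mathbf Z,0,\mathbf Z,0$.

The group $\Gamma$ is locally finite, and $H_1(\Gamma,\mathbf Z)=H_2(\Gamma,\mathbf Z)=0$. Its mod 2 cohomology, recalled in §2.3, shows that after localizing at $2$ we have $H_3(\Gamma,\mathbf Z)=\mathbf Q_2/\mathbf Z_2$ and $H_4(\Gamma,\mathbf Z)=0$. By the Atiyah–Hirzebruch spectral sequence, $\pi_0W=0$. After localizing at $2$, it also gives $\pi_1W=\mathbf Q_2/\mathbf Z_2$ and $\pi_2W=0$.

This proves the first sentence, and shows that $H^2(\Omega^\infty W)=\mathbf Z/2$. The class $[\mathrm{CS}]$ generates this group, since it restricts to $c$ on $\Sigma^{-2}B\Gamma\subset W$.

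Every component of $\mathcal S_1^\infty$ contains families in which a surface of large genus with trivial bundle varies, and a fixed surface is attached to it. These families detect $H^2$ of the first factor. Both gerbes are trivial on them, by §2.6. So on each component $[T]$ is a multiple of $[\mathrm{CS}]$. The multiple does not depend on the component, because an extra handle of type $1$ preserves both gerbes. ∎

### 3.2. Construction of the trivialization

Put $D_b=T\cdot\mathrm{CS}^{-b}$. By Lemma 3.2, it has a unique compatible sequence of trivializations on the stages of $\mathcal S_1^\infty$. Write $\tau^{(j)}_y$ for the $j$-th term, where $y$ denotes the disc.

Consider an operation $\varphi:\mathcal S_n\to\mathcal S_1$ which forgets the discs other than $y$, glues them in pairs, or attaches fixed surfaces to them. It preserves $D_b$ and commutes with adding handles at $y$. Since $H^1(\mathcal S_n^\infty)=0$, we conclude that
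$$\varphi^*\tau_y^{(j)}\ \text{ does not depend on }\varphi. \tag{3.1}$$

Now work on $\mathcal S_2$, with discs $y$ and $x$. By (3.1) with $x$ in the role of $y$, the trivialization $\tau_x^{(i)}$ is unchanged by adding handles at $y$. It therefore defines a compatible sequence on $\mathcal S_2^\infty$, and uniqueness gives
$$\tau_x^{(i)}=\tau_y^{(j)}\qquad\text{for all } i,j .$$
So we have a single trivialization $\tau$, independent of the stage and of the disc.

For a connected cover, the space of choices of a trivialized disc is connected. The space of pairs of disjoint discs is, up to homotopy, the complement of a subset of real codimension two in the space of all pairs. The argument of Lemma 2.1(2) now shows that $\tau$ descends to the moduli of smooth connected covers.

### 3.3. An example, and the value of $b$

Consider a torus with two cone points of order two. Its orbifold fundamental group is
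$$\langle \alpha,\beta,c_1,c_2\mid[\alpha,\beta]c_1c_2,\ c_1^2,\ c_2^2\rangle .$$
Map this group onto the quaternion group $Q_8\subset\mathrm{SL}_2(k)$ by $\alpha\mapsto i$, $\beta\mapsto j$, $c_1\mapsto-1$, $c_2\mapsto1$.

Let $X$ be the double cover on which $\alpha,\beta$ have trivial monodromy and $c_1,c_2$ do not. It has genus two. It carries a connected $Q_8$-torsor, equivariant for the covering involution $\sigma$.

For the associated local system of rank two, $H^0=H^2=0$ and $\dim H^1=4$. The involution acts on the fibres at its two fixed points by $-1$ and $+1$. By the Lefschetz formula its trace on $H^1$ is zero, so its eigenvalues are $1,1,-1,-1$. Both lifts of such an element to the spin group have order four.

Adding a trivial summand $k^{2r-2}$ does not change the class of $T$, by §2.6. Hence $T$ is nontrivial on $B\langle\sigma\rangle$, and so on the moduli of connected $Q_8$-covers. But $D_b$ is trivial there. Therefore $b=1$ and $D_b=D$.

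### 3.4. Proof of Proposition 3.1

*Extension to nodal curves.* A small loop around a boundary divisor is a Dehn twist. It is realized by rotating one of the discs used in an operation $\varphi$. Compare $\varphi$ with the operation that forgets those discs. Then (3.1) shows that $\tau$ agrees on this loop with the distinguished trivialization of §2.5. So $\tau$ extends, by Lemma 2.1(1). It remains to check the three identities when the curves being glued are smooth.

*(N).* The difference between $\tau$ and $\tau^0$ is unchanged by adding handles of type $1$. It vanishes because the mapping class group of a surface of genus at least three is perfect.

*(S).* By (3.1) the identity holds when either curve is fixed. A class in $H^1$ of a product vanishes if it vanishes on both factors.

*(L).* For $\delta$ nodes, let
$$A=(\Gamma\times \mathrm{SO}(2))^\delta\rtimes(\mathbf Z/2\wr S_\delta)$$
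act on $\mathcal S_{1+2\delta}$. Here $\Gamma$ changes the two trivializations in a pair simultaneously, and $\mathrm{SO}(2)$ rotates the two discs in opposite directions. The last factor swaps and permutes the discs. The homotopy quotient parametrizes the data needed to add and smooth $\delta$ unordered nodes, together with the disc $y$.

The failure of (L) is a class in $H^1$ of this quotient, and it extends to $\mathcal S^\infty_{1+2\delta}/\!/A$. By Lemma 3.2, on each component it comes from a character of $\pi_0A$. Since $\Gamma$ is perfect, this is a character of $\mathbf Z/2\wr S_\delta$. Such a character is detected on surfaces with trivial bundle, where it vanishes by (N) and §2.6. Finally, we may forget the disc $y$ by Lemma 2.1(2). ∎

## 4. Proof of Theorem 2.2: step (a)

In this section we prove the theorem over $\mathfrak B_{\mathbf Q}$.

### 4.1. Galois invariance

We use the theorem of Livingston [Li] and Dunfield–Thurston [DT, §6]; see also [AV, §5.1]. Let $Q$ be a finite group and let $g$ be large. Then two connected $Q$-covers of a surface of genus $g$ lie in the same component of moduli if and only if they define the same class in $H_2(Q,\mathbf Z)$.

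Let $\mathfrak R_g=\mathfrak R^G_g\subset\mathfrak M^G$ be the stack of connected $G$-covers of arithmetic genus $g$. Since $H_2(G,\mathbf Z)=0$, it is geometrically connected in characteristic zero for $g\ge g_0(G)$. Fix generators $\gamma_1,\dots,\gamma_a$ of $G$ and arrange that $g_0(G)\geq a$. We use the notation $\mathfrak R_g$ only for $g\ge g_0(G)$.

**Lemma 4.1.** *Let $e^G_g\in H^1(\mathfrak R^G_{g,\bar{\mathbf Q}})$ be classes, for all $G$ and $g$, that are unchanged by adding nodes. Then they all vanish.*

*Proof.* Pull the classes back to $\mathcal S_1$. This pullback is injective, because the covers are connected. Our sequence of handles carries any component of any stage, infinitely often, into a component lying over some $\mathfrak R_g^{G_i}$. So the classes define an element of $H^1(\mathcal S_1^\infty)$, which is zero. ∎

By the comparison theorem, Proposition 3.1 gives trivializations of $D$ on the stacks $\mathfrak R^G_{g,\bar{\mathbf Q}}$. The gluing isomorphisms are defined over $\mathfrak B$, so every conjugate of this system under $\pi_1(\mathfrak B_{\mathbf Q})$ again satisfies (L). By Lemma 4.1, the system is invariant.

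### 4.2. Fixing the constant

Take $\mathbf P^1_{\mathbf Q}$ with the trivial torsor. Add $g$ nodes at rational points, gluing by $\gamma_1,\dots,\gamma_a,1,\dots,1$. Call the result $Z_g$, and choose the points so that $Z_{g+1}$ is obtained from $Z_g$ by adding a node. This is a section of $\mathfrak R_g\to\mathfrak B_{\mathbf Q}$, and $D(Z_g)$ is trivialized by $\tau^0(\mathbf P^1)$.

The objects of $D$ in our invariant geometric class form a gerbe on $\mathfrak B_{\mathbf Q}$ whose pullback to $\mathfrak R_g$ is $D$. Here we use that $\mathfrak R_g$ is geometrically connected. Restriction to the section identifies this gerbe with $D(Z_g)$. So there is a unique trivialization $\tau$ on $\mathfrak R_g$ over $\mathfrak B_{\mathbf Q}$ which induces the geometric one and agrees with $\tau^0(\mathbf P^1)$ at $Z_g$.

We now check three identities over $\mathfrak B_{\mathbf Q}$, keeping $G$ fixed. Each holds geometrically, by Proposition 3.1, and each lives on a geometrically connected stack. So it is enough to check each at one section.

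- **(L)** $\tau$ is unchanged by adding $\delta$ nodes to a curve in $\mathfrak R_g$. Check this at $Z_g\to Z_{g+\delta}$.
- **(N′)** Let $C$ be a connected curve with trivial torsor. Suppose that $Z\in\mathfrak R_g$ is obtained from $C$ by adding $a$ nodes, glued by $\gamma_1,\dots,\gamma_a$. Then $\tau(Z)=\tau^0(C)$. Check this at $Z_g$.
- **(S)** $\tau$ is multiplicative when curves in $\mathfrak R_g$ and $\mathfrak R_h$ are joined at one node. Check this at $Z_g\cup Z_h$, glued by the identity. By (L) we may normalize the nodes of $Z_h$, and then (N′) applies.

### 4.3. Arbitrary curves

Let $X$ be the universal curve over $S=\mathfrak M^G_{\mathbf Q}$. Let $S'$ parametrize a curve $Z\in\mathfrak R_h$ together with one node joining each connected component of $X$ to $Z$. The map $S'\to S$ is smooth and surjective. Its generic fibres are geometrically connected, because the torsor on $Z$ is connected. The curve $X\cup Z$ lies in some $\mathfrak R_g$, and over $S'$ we put
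$$\tau(X)=\tau(X\cup Z)\,\tau(Z)^{-1}. \tag{4.1}$$

Given two choices $Z$ and $Z'$, attach both to $X$, and join $Z$ to $Z'$ by one further node. The space of choices for this last node is connected. If we normalize the nodes between $X$ and $Z'$, we are left with $X\cup Z$ and $Z'$ meeting at one node. So by (L) and (S) the whole curve has trivialization $\tau(X\cup Z)\tau(Z')$. By symmetry this equals $\tau(X\cup Z')\tau(Z)$.

By Lemma 2.1, formula (4.1) therefore descends to $S$ and is independent of $h$. On $\mathfrak R_g$ it agrees with the earlier definition, by (S). We check (b), (c) and (d), using Lemma 2.1(2) to make auxiliary choices.

- **(b)** Join $Z$ to each component of $X$, and by a second set of nodes to each component of $\tilde X$. Both $X\cup Z$ and $\tilde X\cup Z$ are partial normalizations of the resulting curve. Apply (L).
- **(c)** Attach $Z$ to $X_1$ and $Z'$ to $X_2$, and join $Z$ to $Z'$ at one node. Apply (S) twice.
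- **(d)** Take $Z=Z_h$ and glue by the identity. Apply (N′).

### 4.4. Change of group and uniqueness

Any system satisfying (b) and (c) satisfies (4.1). It is therefore determined by its restrictions to the $\mathfrak R_g$. If it also satisfies (d), its value at $Z_g$ is forced. So it is determined by its restrictions to the stacks $\mathfrak R_{g,\bar{\mathbf Q}}$.

Let $G\subset G'$, and pull back the system for $G'$ to $\mathfrak M^G$. It satisfies (b), (c) and (d). On $\mathfrak R^G_{g,\bar{\mathbf Q}}$ it agrees with the system for $G$: add nodes to reach $\mathfrak R^{G'}_{g'}$, and use (b) together with Proposition 3.1(L). This proves (a).

Two systems satisfying (a)–(d) agree geometrically by Lemma 4.1, and hence agree.

## 5. Proof of Theorem 2.2: step (b)

It remains to extend $\tau$ over each prime $p\nmid2\ell$. Properties (a)–(d) and uniqueness then follow from Lemma 2.1(1), since all the stacks involved are smooth over $\mathbf Z[1/2\ell]$.

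### 5.1. The residue

Let $(X,V)$ be an $\bar{\mathbf F}_p$-point of $\mathfrak M^G$, and let $R$ be the strict local ring of a smooth chart at this point. The gerbe $D$ has a unique trivialization over $R$. Over $R[1/p]$ it differs from $\tau$ by an element
$$\varrho(X,V)\in H^1(R[1/p])=\mathbf Z/2,$$
a group generated by the class of $\sqrt p$. We must show that $\varrho=0$.

The function $\varrho$ is constant on connected families of curves in characteristic $p$. By (b), (c) and (d) in characteristic zero, it is unchanged by normalization, is additive in disjoint unions, and vanishes for trivial $V$.

### 5.2. Covers and linear systems

**Lemma 5.1.** *Let $f:Y\to X$ be a finite separable map of degree $d\ge2$ between smooth curves over $\bar{\mathbf F}_p$, with $X$ connected. Let $\mathcal M$ be a line bundle of sufficiently large degree on each component of $Y$, and put $\mathcal L=\mathrm{Nm}(\mathcal M)$. Then the linear system $|\mathcal L\boxtimes\mathcal O(d)|$ on $X\times\mathbf P^1$ contains:*

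- *a nodal curve $C_0$ whose normalization is $Y\to X$;*
- *a nodal curve $C_\infty$ whose normalization is $d$ disjoint copies of $X$.*

*The members with a singularity other than a node form a subset of codimension at least two.*

*Proof.* A general pair of sections of $\mathcal M$ defines a map $\phi:Y\to\mathbf P^1$. The image of $(f,\phi)$ is cut out by a norm, and so lies in the linear system.

Over the finitely many branch points of $f$, a general $\phi$ is unramified and separates the points of each fibre. Elsewhere there are two possible failures. Three points of a fibre may have the same value of $\phi$, or two may have the same value and the same derivative. Each is a one-parameter family of conditions of codimension two, because $\mathcal M$ has large degree. So a general $\phi$ gives $C_0$.

For $C_\infty$, write $\mathcal L$ as a product of $d$ line bundles of large degree, and apply the same construction to the trivial cover.

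Finally, $\mathcal L\boxtimes\mathcal O(d)$ separates $2$-jets. So having a degenerate singularity at a given point of the surface is a condition of codimension four. ∎

The members that are at worst nodal form a connected family, and $V$ pulls back to it from $X$. Therefore
$$\varrho(Y,f^*V)=d\cdot\varrho(X,V). \tag{5.1}$$

### 5.3. Conclusion of the argument

We may assume that $X$ is smooth and connected. Let $Q\subset G$ be a Sylow $2$-subgroup, and let $Y$ be the quotient of the $G$-torsor by $Q$. Then $Y\to X$ is étale of odd degree, and $f^*V$ comes from a $Q$-torsor on $Y$. By (5.1), it is enough to show that $\varrho(Y,f^*V)=0$.

Lift $X$ and its torsor to characteristic zero. The class of the lift of $Y$ in $H_2(Q,\mathbf Z)$ is the transfer of the class of the lift of $X$ in $H_2(G,\mathbf Z)=0$. So it is zero.

Let $Y^0$ be the curve $Y$ with the trivial $Q$-torsor. Add nodes to $Y$ and to $Y^0$ until both are connected $Q$-covers of the same large genus. This changes neither $\varrho$ nor the homology classes of the lifts. By the theorem quoted in §4.1, the lifts lie in the same geometric component of moduli in characteristic zero.

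Since $p\nmid\#Q$, the geometric components in characteristic zero and in characteristic $p$ correspond bijectively [DM, §5]. So the two curves lie in one connected family in characteristic $p$. Hence $\varrho(Y,f^*V)=\varrho(Y^0)=0$. This proves Theorem 2.2. ∎

## 6. Square roots of central values

### 6.1. Proof of Theorem A

Apply Theorem 2.2 to $\bar V\otimes_Fk$ over $S=\operatorname{Spec}\mathbf F_q$. Choose the half twist on which geometric Frobenius acts by $-1/\sqrt q$.

A trivialization of $T$ is then a lift of $-\bar{\mathrm F}$ to $\mathrm{Spin}(H\otimes k)$. The trace map $R\Gamma(X)\to R\Gamma(\mathbf F_q)[-2]$ is an isomorphism on $H^3$ and on $H^4$. So the trivializations of the gerbe $\mathrm{CS}$ are the elements of the set $\mathrm{CS}(X,V)$. (For disconnected $X$ we take this as the definition of that set.) Thus $\tau$ gives a bijection between the two sets. It is equivariant for $\mathrm{Gal}(k/F)$, by uniqueness.

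The fibre of $\mathrm{Spin}(H)\to\mathrm{SO}(H)$ over $-\bar{\mathrm F}$ is finite étale over $\Lambda$. Its $\Lambda'$-points are therefore the same as its $k$-points. Let $\tilde g_t$ be the lift corresponding to $t$, and put
$$\sqrt L(X,V;t)=\mathrm{Trd}(\tilde g_t).$$
By (2.2) its square is $\det(1-\bar{\mathrm F})$. The other assertions are clear from the construction. ∎

### 6.2. The formula of Abdurrahman and Venkatesh

The Galois group acts on the lifts of an element of $\mathrm{SO}(H)(F)$ through its spinor norm. For $-\bar{\mathrm F}$ this is the class of $L(X,\bar V)$ when that value is nonzero, by (2.2).

On the other side, the Galois-equivariant structure on $c$ is unique. It is therefore the one given by the equivariant étale Chern class over $\operatorname{Spec}F$. By definition, $c_{\mathrm{et}}$ is the Künneth component of this class in $H^3(\mathrm{Sp}_{2r}(F))\otimes H^1(F)$. So the Galois set $\mathrm{CS}(X,V)$ has class $\mathrm{trace}_X(\bar V^*c_{\mathrm{et}})$.

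This proves (1.1) when the value is nonzero. Replacing $\sqrt q$ by $-\sqrt q$ gives the statement about the spinor norm of $\bar{\mathrm F}$ in general.

### 6.3. Proof of Theorem B

By [FM], $H^3(\check G(k))=0$ and $H^4(\check G(k))=H^4(B\check G(\mathbf C),\mathbf Z)/2$. Since $M$ is anomaly-free, $M^*c$ is the coboundary of a $3$-cochain on $\check G(k)$. This cochain is unique modulo coboundaries, so its class is Galois-invariant.

Pulling it back gives a Galois-invariant element of $\mathrm{CS}(X,M_\rho)$. The corresponding square root lies in $\Lambda$, which proves (a).

In a family, the same cochain trivializes the gerbe $\mathrm{CS}$ on $S$. Through $\tau$ it trivializes $T$, that is, it lifts the residual monodromy to the spin group. Since $\mathrm{Spin}\to\mathrm{SO}$ is finite étale, this determines a lift over $\Lambda$. Compatibility with base change gives (b). ∎

**Remark 6.1.** The proof of uniqueness in §4 uses only two properties of the group. The subgroups $G$ have vanishing integral $H_1$ and $H_2$, and $H^3(\Gamma)=0$. Both hold for $\check G(k)$.

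So the spin structures of Theorem B are the only ones for $\check G$-local systems that satisfy the analogues of (a)–(d). Any other construction with those properties must give the same signs. In particular, the preferred square root is multiplicative in direct sums of anomaly-free representations.

## 7. Compatible local systems

We now prove Theorem C. Changing $t$ changes $f^*t$ by $d=\deg f$, which is even. So $f^*t$ does not depend on $t$, and it is Galois-invariant. Put
$$s_\lambda=\sqrt L(Y,f^*V_\lambda;f^*t)\in\mathfrak o_{E,\lambda}.$$
Its square is the element $L(Y,f^*V)$ of $E$.

Let $\iota$ and $\iota'$ be embeddings of $\bar E$ into $\bar E_\lambda$ and $\bar E_{\lambda'}$ over $E$, where we allow $\lambda=\lambda'$. It is enough to prove that
$$\iota^{-1}s_\lambda=\iota'^{-1}s_{\lambda'}. \tag{7.1}$$
Indeed, the common value is then fixed by $\mathrm{Gal}(\bar E/E)$.

We may assume that $L(Y,f^*V)\ne0$. Then $L(X,V)\neq0$ as well, since the cohomology of $X$ is a summand of that of $Y$.

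### 7.1. A family over the line

For odd $n$, the ratio $\mathrm{Trd}(\tilde g^n)/\mathrm{Trd}(\tilde g)$ is a universal symmetric Laurent polynomial in the eigenvalues of $g$. For $g=-\bar{\mathrm F}$ it is independent of $\lambda$, and it is nonzero for all large primes $n$. So we may replace $\mathbf F_q$ by an extension of large odd prime degree.

We may then assume that the curves $C_0$ and $C_\infty$ of Lemma 5.1 are defined over $\mathbf F_q$, by equations $a_0$ and $a_\infty$. For a general section $a_1$, the equation
$$a_0+ua_1+u^2a_\infty=0$$
defines a family of curves $C_u$ over $\mathbf P^1$. All its members are at worst nodal, by the last assertion of Lemma 5.1. They are smooth over a dense open set $B\subset\mathbf P^1$.

Pull back $V_\lambda$ and $t$ to this family. By (2.3) at $u=0$, the residual $\mathcal H^0$ vanishes on $B$. As in §6.3, we obtain a spin structure on the $\lambda$-adic local system $\mathcal H^1_\lambda$ over $B$, defined over at most an unramified quadratic extension of the coefficients. Let $\Delta_\lambda$ be its spinor local system over $\bar E_\lambda$.

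At each missing point, the inertia group is lifted with odd order modulo $\lambda$. So it acts unipotently on $\Delta_\lambda$.

Let $\phi_0$ and $\phi_\infty$ be lifts of Frobenius in the decomposition groups at $0$ and $\infty$. By properties (b) and (c) of $\tau$, together with (2.2),
$$\operatorname{tr}(\phi_0\mid\Delta_\lambda)=\nu_0\,s_\lambda,\qquad \operatorname{tr}(\phi_\infty\mid\Delta_\lambda)=\nu_\infty\,L(X,V)^{d/2}. \tag{7.2}$$
Here
$$\nu_u=\det(\phi_u\mid N_0)^{-r}\det(1+\phi_u\mid N),$$
where $N_0$ and $N$ are the $\lambda$-adic versions of the spaces of §2.5 for $C_u$. These factors lie in $E$ and are independent of $\lambda$. They are nonzero, because the eigenvalues on $N$ have absolute value $q^{-1/2}$.

### 7.2. Companions

The characteristic polynomials of Frobenius on $\mathcal H^1_\lambda$ are independent of $\lambda$, since they are $L$-functions. The squares of the Frobenius eigenvalues on $\Delta_\lambda$ are products of eigenvalues on $\mathcal H^1_\lambda$. So the eigenvalues on $\Delta_\lambda$ are algebraic, and $\iota'\iota^{-1}$ carries them to units.

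By L. Lafforgue [La, Théorème VII.6], there is then a semisimple local system $\Delta'$ on $B$ over $\bar E_{\lambda'}$ whose Frobenius traces correspond to those of $\Delta_\lambda$. By Deligne [De, Théorème 9.8], the semisimplified local representations of $\Delta'$ and $\Delta_\lambda$ also correspond at the missing points. In particular $\Delta'$ has unipotent local monodromy, and its traces at $\phi_0$ and $\phi_\infty$ correspond to those in (7.2).

Let $\mathbf G$ be the Zariski closure of the image of $\pi_1(B)$ acting on $\Delta'\oplus\Delta_{\lambda'}$. By (2.2) and Chebotarev,
$$(\operatorname{tr}\Delta')^2=(\operatorname{tr}\Delta_{\lambda'})^2\quad\text{on }\mathbf G.$$
So on each connected component of $\mathbf G$ the two traces agree up to a constant sign.

All inertia groups act unipotently, and so map into the identity component. Since $\mathbf P^1$ is geometrically simply connected, the map $\pi_1(B)\to\pi_0(\mathbf G)$ factors through $\mathrm{Gal}(\bar{\mathbf F}_q/\mathbf F_q)$. Therefore $\phi_0$ and $\phi_\infty$ lie in the same component.

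The second formula in (7.2) is nonzero and independent of $\lambda$, so the sign on this component is $+1$. The first formula then gives (7.1). ∎
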